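\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Agr}{\mathcal{A}_g[r]}
\newcommand{\pdiv}{\mathscr{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\tT}{\widetilde{T}}
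\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\pf}[2]{#1[[#2^{1/p^\infty}]]}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Abelian varieties not isogenous to members of a family]{Abelian varieties not isogenous to any member of a given family in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the generic member of a family of abelian varieties in characteristic $p$ is isogenous to no member of a second family. We prove that a dense set of closed fibers have the same property, over every algebraically closed field except $\Fpbar$. Nothing is assumed about Newton polygons or monodromy. Over a global function field we show that the exceptional fibers all satisfy one differential equation, and so have density zero with a power saving. This extends a theorem of Shankar and Tsimerman. The proof rests on a zero estimate on Igusa varieties which is uniform in the isogeny.
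\end{abstract}

\maketitle

\section{Introduction}

We study the following problem: \emph{given two families of abelian varieties over an algebraically closed field $F$, when does the first have a member, defined over $F$, which is isogenous to no member of the second?} If the first family is the universal one over $\Ag$ and the second consists of Jacobians, this is a question of Katz and Oort. Poonen suggested allowing any proper subvariety $D\subset\Ag$ as the second family.

For $F=\ol\Q$, points of $\Ag$ isogenous to no point of $D$ were found by Chai--Oort \cite{CO}, assuming the Andr\'e--Oort conjecture, and unconditionally by Tsimerman \cite{Tsi}. Masser and Zannier \cite{MZ} showed that there are such points of degree bounded in terms of $g$, and that in a suitable count almost all points qualify. For powers of abelian varieties over $\ol{\Q(t)}$, see \cite{dGFS}.

In characteristic $p$ the main difficulty comes from isogenies of $p$-power degree. Shankar and Tsimerman \cite[Theorem 1.1]{ST21} proved that for $F=\ol{\F_p(t)}$ and $g>1$, every divisor $D\subset\Ag$ misses the isogeny class of some $F$-point. Their point is the generic point of an ordinary curve with maximal monodromy and with prescribed singularities at hypersymmetric points. The construction does not treat typical points, and does not bound the field of definition independently of $D$. More recently, Lam and Shankar \cite{LS} proved that the prime-to-$p$ Hecke orbit of an ordinary $F$-point with big monodromy meets $D$ in a finite set.

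In this paper we treat two arbitrary families. Let $X$ and $Y$ be schemes of finite type over a field $K$ of characteristic $p$, with $X$ integral, and let $A\to X$ and $B\to Y$ be abelian schemes.

\begin{defn}
Let $L\supset K$ be a field. A point $x\in X(L)$ is \emph{isogenous to a point of $Y$} if $A_x$ is isogenous over $\ol L$ to $B_y$ for some $y\in Y(\ol L)$.
\end{defn}

Isogenies $A_x\to B_y$ are parametrized by a scheme locally of finite type over $X\times_KY$. So this property depends only on the point of the scheme $X$ underlying $x$. If it holds at the generic point, then it holds on a dense open set. Our main theorem says that this is the only obstruction.

\begin{theorem}\label{thm:main}
Let $F$ be an algebraically closed field of characteristic $p$ other than $\Fpbar$, and let $A\to X$ and $B\to Y$ be as above, with $K=F$. If the generic point of $X$ is not isogenous to a point of $Y$, then the points of $X(F)$ which are not isogenous to a point of $Y$ are Zariski dense in $X$.
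\end{theorem}

The restriction on $F$ is necessary: by \cite[Theorem 4.1]{ST18}, a proper subvariety of a product of $270$ modular curves meets every isogeny class of $\Fpbar$-points of that product.

Over global fields we show that almost every point works. Let $K$ be a finite separable extension of $\F_p(t)$, and let $\partial^{(0)},\partial^{(1)},\dots$ be the Hasse derivatives on $\Ks$ with respect to $t$.

\begin{theorem}\label{thm:density}
Let $K$ be as above, and let $z=(z_1,\dots,z_n)\colon X\to\A^n_K$ be \'etale. Suppose that the generic point of $X$ is not isogenous to a point of $Y$, and put
\[
\Sigma=\{z(x) : x\in X(\Ks)\text{ is isogenous to a point of }Y\}.
\]
\begin{enumerate}
\item Some non-zero polynomial over $\ol K$ in finitely many of the $\partial^{(l)}z_j$ vanishes on all of $\Sigma$.
\item There is $\delta>0$ such that, of the $p^{nh}$ tuples in $\F_p[t]^n$ with entries of degree less than $h$, only $O(p^{(n-\delta)h})$ lie in $\Sigma$.
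\item For every place $v$ of $K$, the set $\Sigma\cap K^n$ is nowhere dense in $K_v^n$.
\end{enumerate}
\end{theorem}

Part (2) is a characteristic $p$ counterpart of the theorem of Masser and Zannier. Our proof uses a compactness argument and gives no explicit value of $\delta$. When $Y$ is finite, Theorem \ref{thm:main} follows from the specialization theorems for N\'eron--Severi groups of Ambrosi \cite{Amb} and Christensen \cite{Chr}. Part (3) is in the spirit of Maulik--Poonen \cite{MP}.

\subsection{Other results}

For a symmetric Newton polygon $\nu$, let $N_\nu\subset\Ag$ be its open Newton stratum and $c(\nu)$ the dimension of its central leaves (see \S\ref{sec:leaves}). For the ordinary polygon, $c(\nu)=\dim\Ag$.

\begin{theorem}\label{thm:newton}
Let $D\subset\Ag$ be a subvariety over $\ol{\F_p(t)}$ with $\dim(D\cap N_\nu)<c(\nu)$. Then there is a principally polarized abelian variety with Newton polygon $\nu$ which is not isogenous to any point of $D$. It can be defined over an extension of $\F_p(t)$ of degree bounded in terms of $g$ and $p$, and in terms of $g$ alone if $\nu$ is ordinary.
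\end{theorem}

The bound $c(\nu)$ is optimal, because a central leaf meets every isogeny class in $N_\nu$. The ordinary case is the theorem of Shankar and Tsimerman, with a degree bound independent of $D$. For Jacobians no field extension is needed.

\begin{theorem}\label{thm:rational}
For every prime $p$ and every $g\geq4$, there are an abelian scheme $A$ of relative dimension $g$ over a dense open subset $X\subset\A^n_{\F_p}$, and $\delta>0$, with the following property. All but $O(p^{(n-\delta)h})$ of the tuples $z\in\F_p[t]^n$ with entries of degree less than $h$ lie in $X(\F_p(t))$ and give an abelian variety $A_z/\F_p(t)$ which is ordinary, geometrically simple, and not geometrically isogenous to the Jacobian of a stable curve.
\end{theorem}

These examples are Prym varieties of ramified covers. We do not claim that they are principally polarized over $\F_p(t)$.

\subsection{Ideas of Proofs}

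As in \cite{ST21}, we look for a condition on jets which no isogeny can destroy. After some reductions, both families map to one central leaf. A unipotent formal group $U$ acts simply transitively on the formal neighborhoods of the Igusa variety above it. This action is due to Caraiani--Scholze \cite{CS}, and was applied to Hecke orbits in \cite{DvH}. It takes the place of Serre--Tate coordinates. An isogeny of any degree acts on $U$ through conjugation by an element $\gamma$ of a $p$-adic Lie group.

The substitution $t\mapsto t+\epsilon$ turns a point $x\in X(\Ks)$ into a formal arc. If $x$ is isogenous to a point of $Y$, then $\gamma$ carries this arc into $Y$. Our zero estimate, Theorem \ref{thm:zero}, says that $\gamma$ then carries the whole formal neighborhood of $x$ into $Y$, unless the coefficients of the arc satisfy a polynomial equation \emph{independent of $\gamma$}. In the first case the isogeny deforms to the generic point of $X$. The second case is the differential equation.

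The elements $\gamma$ are unbounded, and may act by very different powers of Frobenius in different directions. We therefore enlarge the set of conjugations to a locally compact group of polynomial self-maps of $U$, on which Frobenius acts as a contraction. We approximate $\gamma$ in this group one scale at a time. Each new scale increases the dimension of a certain subvariety, so the process stops.

Treating $u$ and $u^{q^M}$ as independent variables for large $M$ is an idea from Chai's rigidity theorem \cite{Cha}. The fact that conditions on formal neighborhoods are Zariski closed in the Igusa tower is used in \cite[\S5.2]{ST21}, also following Chai. Differential equations satisfied by isogeny classes go back to Buium \cite{Bui} in characteristic zero, and the passage to saturated fields in characteristic $p$ is familiar from Hrushovski \cite{Hru}.

\subsection{Structure of Paper}

Section 2 recalls central leaves and Igusa varieties. Section 3 describes the group $U$ and the effect of isogenies on it. The zero estimate is proved in Section 4, and Theorems \ref{thm:main} and \ref{thm:density} in Section 5. Section 6 contains the proofs of Theorems \ref{thm:newton} and \ref{thm:rational}.

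\section{Preliminaries on central leaves}

\subsection{Leaves and Igusa varieties}\label{sec:leaves}

Fix an odd prime $r\neq p$. Let $\Agr$ be the fine moduli space of principally polarized abelian varieties with symplectic level $r$ structure, over a finite field $\F_q$ containing the $r$th roots of unity. We write $\Fr$ for the $q$th power map of an $\F_q$-algebra, and for the maps it induces on points.

\begin{defn}
A principally polarized $p$-divisible group $\pdiv/\F_q$ is \emph{standard} if it is a product of isoclinic groups, on each of which the Frobenius endomorphism $\pi$ acts as a power of $p$.
\end{defn}

Every symmetric Newton polygon is that of a standard group, for suitable $q$, and products of standard groups are standard. Fix a standard $\pdiv$ of dimension $g$ with Newton polygon $\nu$, and put $E=\End(\pdiv)$. Then $\pi=\sum_ap^{n_a}e_a$, where the $e_a\in E$ are the projectors onto the isoclinic parts and the $n_a$ are distinct. An endomorphism of $\pdiv$ over any field commutes with the $e_a$, hence with $\pi$, and so lies in $E$. Let $\dagger$ be the involution given by the polarization, and put
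\[
J=\{\gamma\in E[1/p]:\gamma^\dagger\gamma=1\},\qquad \Gamma=J\cap E.
\]

The \emph{central leaf} $\cC=\cC(\pdiv)\subset\Agr$ is the locus where the polarized $p$-divisible group is geometrically isomorphic to $\pdiv$. We use the following known facts.

\begin{enumerate}
\item[(a)] The leaf $\cC$ is locally closed and smooth, of pure dimension $c(\nu)$ depending only on $\nu$ \cite[\S3]{Oor}.
\item[(b)] Over an algebraically closed field, a polarized $p$-divisible group is determined up to quasi-isogeny by its Newton polygon \cite[\S3]{Oor}. Hence every abelian variety with polygon $\nu$ over such a field is isogenous to a point of $\cC$.
\item[(c)] For a perfect $\F_q$-algebra $R$, let $\Ig(R)$ be the set of pairs $w=(A_w,\alpha_w)$, where $A_w\in\cC(R)$ and $\alpha_w\colon A_w[p^\infty]\to\pdiv_R$ is an isomorphism of polarized $p$-divisible groups. This functor is represented by a pro-finite-\'etale $\Gamma$-torsor $\Ig$ over the perfection of $\cC$ \cite[\S4.3, in particular Proposition 4.3.8]{CS}.\footnote{In \cite{CS} the base field is $\Fpbar$, and polarizations are preserved up to a multiplier in $\Z_p^\times$. The base change of our $\Ig$ is the locus where the multiplier is $1$.}
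\end{enumerate}

\begin{lemma}\label{lem:toleaf}
Let $X$ be integral and of finite type over a field containing $\F_q$, and let $A\to X$ be an abelian scheme with generic Newton polygon $\nu$. Then there are an integral \'etale $X$-scheme $X'$ and a morphism $X'\to\cC$ whose abelian scheme is isogenous to $A_{X'}$.
\end{lemma}

\begin{proof}
Let $L$ be the function field of $X$. By (b), $A_{\ol L}$ is isogenous to some $y\in\cC(\ol L)$. For large $N$ the point $\Fr^Ny$ is defined over $L^{\mathrm{sep}}$, and it is isogenous to $y$. Geometric homomorphisms between abelian varieties over $L^{\mathrm{sep}}$ are defined over $L^{\mathrm{sep}}$. Now spread out.
\end{proof}

\subsection{Polarized isogenies}

The next lemma is a form of a theorem of Orr \cite[Theorem 1.1]{Orr}, based on Zarhin's trick.

\begin{lemma}\label{lem:orr}
If $(A,\lambda)$ and $(B,\mu)$ are principally polarized abelian varieties over a field and $A$ is isogenous to $B$, then there is a quasi-isogeny $\psi\colon A^4\to B^4$ with $\psi^*\mu^4=\lambda^4$.
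\end{lemma}

\begin{proof}
Let $\phi\colon A\to B$ be an isogeny, and write $\phi^*\mu=\lambda\circ a$. Then $\Q[a]$ is a product of totally real fields, fixed by the Rosati involution, and $a$ is totally positive. By Siegel's theorem, $a^{-1}$ is a sum of four squares in $\Q[a]$. Multiplication by the corresponding quaternion is a matrix $m\in M_4(\Q[a])$ with $m^{T}m=a^{-1}$. Take $\psi=(\phi\times\phi\times\phi\times\phi)\circ m$.
\end{proof}

\section{Isogenies and formal neighborhoods}

The group $U$ and its action come from \cite[\S\S4.2--4.3]{CS}. We derive what we need directly from Drinfeld's rigidity lemma and the Serre--Tate theorem \cite[\S1]{Kat}.

\subsection{The group $U$}

A \emph{test ring} is a perfect $\F_q$-algebra $R$ which is complete and separated for the $I$-adic topology, for some finitely generated ideal $I$. Any such $I$ is an \emph{ideal of definition}. We write $R^{\circ\circ}=\sqrt I$. Maps of test rings are continuous.

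For a perfect ring $D$ and variables $u=(u_1,\dots,u_n)$, let $\pf{D}{u}$ be the $(u)$-adic completion of $D[u^{1/p^\infty}]$. It is a test ring. Its elements are the series $\sum c_\beta u^\beta$, with $\beta\in\Z[1/p]^n_{\geq0}$, having finitely many terms below any given degree. A map from it to a test ring $R$ amounts to a ring map $D\to R$ together with $n$ elements of $R^{\circ\circ}$.

By rigidity, the ring $\End(\pdiv_{R/I})[1/p]$ does not depend on $I$ and is functorial in $R$. Let $\fn(R)$ be the ideal of elements which vanish modulo $R^{\circ\circ}$, and put
\[
U(R)=\{s\in1+\fn(R):s^\dagger s=1\}.
\]
Functoriality of the relative Frobenius gives
\begin{equation}\label{eq:frob}
\Fr(f)=\pi f\pi^{-1}\qquad\text{for } f\in\End(\pdiv_{R/I})[1/p].
\end{equation}

\begin{lemma}\label{lem:triangular}
If $f\in\fn(R)$, then $e_bfe_a=0$ unless $n_b>n_a$. Consequently $\fn(R)$ is nilpotent, of order independent of $R$, and $U(R)$ is a group. Each $s\in U(R)$ is an automorphism of $\pdiv_{R/I}$ for some ideal of definition $I$.
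\end{lemma}

\begin{proof}
We may assume that $f\in\End(\pdiv_{R/I})$. Its restriction to $\pdiv[p^m]$ vanishes modulo finitely many nilpotent elements. So $\Fr^N(f)$ is divisible by $p^m$ for large $N$. By \eqref{eq:frob}, the same holds for $p^{N(n_b-n_a)}e_bfe_a$. If $n_b\le n_a$, then $e_bfe_a$ is divisible by every $p^m$, and so is zero.

For $s\in U(R)$ it follows that $\Fr^N(s)$ is an automorphism of $\pdiv_{R/I}$ for large $N$. Then $s$ is an automorphism over $R/\Fr^{-N}(I)$.
\end{proof}

\subsection{The action on the Igusa variety}

Let $w\in\Ig(R)$ and $s\in U(R)$, and choose $I$ so that $s$ is an automorphism of $\pdiv_{R/I}$. Through the isomorphism $s\circ\alpha_w$ over $R/I$, each $\pdiv_{R/I^m}$ is a polarized deformation of $A_w[p^\infty]_{R/I}$. The Serre--Tate theorem gives compatible points of $\Agr(R/I^m)$ with trivialized $p$-divisible groups. As $\Agr$ is quasi-projective, they come from a point $sw\in\Ig(R)$. It is characterized by
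\begin{equation}\label{eq:action}
A_{sw}\equiv A_w\quad\text{and}\quad\alpha_{sw}\equiv s\circ\alpha_w\pmod I,
\end{equation}
and does not change if $I$ is enlarged.

This is a free action of $U(R)$ on $\Ig(R)$, natural in $R$. For $\kappa\in\Gamma$ we have $\kappa(sw)=(\kappa s\kappa^{-1})(\kappa w)$. The orbits are the fibers of $\Ig(R)\to\Ig(R/R^{\circ\circ})$. Indeed, if $w\equiv w'$ modulo $R^{\circ\circ}$, then $A_w\equiv A_{w'}$ modulo some ideal of definition, because $\cC$ is of finite type. Then $w'=sw$ for $s=\alpha_{w'}\alpha_w^{-1}$.

\begin{proposition}\label{prop:isogeny}
Let $\Omega$ be a perfect field and $w_1,w_2\in\Ig(\Omega)$. Let $\psi\colon A_{w_1}\to A_{w_2}$ be a quasi-isogeny preserving the polarizations, and put $\gamma=\alpha_{w_2}\psi\alpha_{w_1}^{-1}\in J$. Let $R$ be a test ring over $\Omega$, let $s\in U(R)$, and put $s'=\gamma s\gamma^{-1}$.
\begin{enumerate}
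\item There is a quasi-isogeny $A_{sw_1}\to A_{s'w_2}$ over $R$ congruent to $\psi$ modulo $R^{\circ\circ}$.
\item Let $\sigma\colon\Omega\to R$ be a map of $\F_q$-algebras congruent to the structure map modulo $R^{\circ\circ}$. If $\sigma(w_1)=sw_1$, then $\sigma(w_2)=s'w_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N$ such that $N\psi$ is an isogeny. Isogenies which multiply the polarization by $N^2$ are parametrized by a scheme $H$, finite over $\Agr\times\Agr$.

(1) Modulo a suitable $I$, we may view $N\psi$ as a map $A_{sw_1}\to A_{s'w_2}$. It induces the endomorphism $s'N\gamma s^{-1}=N\gamma$ of $\pdiv_{R/I}$, which lifts to $R$. By Serre--Tate we get compatible points of $H(R/I^m)$, hence a point of $H(R)$.

(2) Write $\sigma(w_2)=s''w_2$. Since $H$ is of finite type, $\sigma(\psi)\equiv\psi$ modulo some ideal of definition. Applying $\sigma$ to the definition of $\gamma$, which it fixes, gives $\gamma=s''\gamma s^{-1}$.
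\end{proof}

\subsection{Polynomial maps}

Let $\fP$ be the $\Q_p$-vector space of natural transformations $U\to\fn$ spanned by the maps
\[
s\longmapsto f_0(s-1)f_1\cdots(s-1)f_k,\qquad k\geq1,\quad f_0,\dots,f_k\in E.
\]
Let $\fP_0$ be the $\Z_p$-span of these maps. By Lemma \ref{lem:triangular}, $\fP$ is a finite-dimensional nilpotent algebra under \emph{pointwise} multiplication, and $\fP_0$ is a lattice closed under multiplication.

Let $\cP$ be the closed subgroup of $1+\fP$ consisting of the maps with values in $U$. It contains the map $s\mapsto\gamma s\gamma^{-1}$ for each $\gamma\in J$. Its identity element is the constant map $1$.

Since $\pi$ is central in $E$, the formula
\begin{equation}\label{eq:Phi}
(\Phi P)(s)=\pi P(s)\pi^{-1}=\Fr(P(s))=P(\Fr s)
\end{equation}
defines an automorphism $\Phi$ of $\fP$ and of $\cP$. Lemma \ref{lem:triangular} shows that $\Phi\fP_0\subset p\fP_0$. Therefore the groups
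\[
\cP_M=\cP\cap(1+\Phi^M\fP_0)=\Phi^M\cP_0,\qquad M\in\Z,
\]
are compact and open in $\cP$. They decrease with $M$, have union $\cP$, and form a basis of neighborhoods of $1$.

\section{A zero estimate}

Let $\cX$ be an affine $\F_q$-scheme with an \'etale map $z\colon\cX\to\A^n$ and a morphism $\cX\to\cC$. Let $\tX$ be the pullback of $\Ig$ to the perfection of $\cX$.

Let $R$ be a test ring, $x\in\tX(R)$ and $b\in(R^{\circ\circ})^n$. The pair $(R,R^{\circ\circ})$ is henselian, and $\tX$ is affine and pro-\'etale over the perfection of $\A^n$. So there is a unique point $x+b\in\tX(R)$ with coordinates $z(x)+b$ which is congruent to $x$ modulo $R^{\circ\circ}$. Let
\[
\theta(x,b)\in U(R)
\]
be the element carrying the image of $x$ in $\Ig(R)$ to that of $x+b$. It is natural in $R$. In particular, by \eqref{eq:Phi},
\begin{equation}\label{eq:theta}
(\Phi^MQ)(\theta(x,b))=Q\big(\theta(\Fr^Mx,b^{q^M})\big)\qquad(Q\in\cP,\ M\in\Z).
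\end{equation}
Also $\theta(\kappa x,b)=\kappa\theta(x,b)\kappa^{-1}$ for $\kappa\in\Gamma$.

An \emph{arc} over a field $\Omega$ is a tuple $b=(b_1,\dots,b_n)$ of series $b_j=\sum_{l\geq1}a_{jl}\epsilon^l\in\Omega[[\epsilon]]$. For a polynomial $\Delta$ in the coefficients $a_{jl}$, we write $\Delta(b)$ for its value. Fix an affine open $\cC^\circ\subset\cC$. Its preimage $\Ig^\circ\subset\Ig$ is affine, and is stable under $\Gamma$ and $U$.

\begin{theorem}\label{thm:zero}
Let $f$ be a regular function on $\cC^\circ$. There is a non-zero polynomial $\Delta\in\F_q[a_{jl}]$ with the following property. Let $\Omega\supset\F_q$ be algebraically closed, let $x\in\tX(\Omega)$, $y\in\Ig^\circ(\Omega)$ and $P\in\cP$, and let $b$ be an arc over $\Omega$ with $\Delta(b)\neq0$. If
\[
f\big(P(\theta(x,b))\,y\big)=0\quad\text{in }\pf{\Omega}{\epsilon},
\]
then
\[
f\big(P(\theta(x,u))\,y\big)=0\quad\text{in }\pf{\Omega}{u}.
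\]
\end{theorem}

\subsection{Two lemmas}

\begin{lemma}\label{lem:generic}
Let $L_0\subset L$ be perfect fields, with $L_0$ of finite transcendence degree over $\F_q$. Let $b$ be an arc over $L$ whose coefficients are algebraically independent over $\F_q$. If $H\in\pf{L_0}{u}$ and $H(b)=0$, then $H=0$.
\end{lemma}

\begin{proof}
Write $a_{\le m}$ for the coefficients $a_{jl}$ with $l\le m$. The transcendence degree of $L_0(a_{\le m})$ over $\F_q(a_{\le m})$ is non-increasing in $m$. Choose $m$ from which on it is constant. The $a_{jl}$ with $l>m$ are then algebraically independent over the perfect closure $L_1$ of $L_0(a_{\le m})$. We may therefore set $a_{jl}=0$ for $l>m+1$ in the identity $H(b)=0$. This gives $H(c+\epsilon^{m+1}a)=0$, where $c$ is the truncation of $b$ in degree $m$ and $a=(a_{j,m+1})_j$.

Now $H(c+u)$ is a series in $\epsilon$ and $u$ over $L_1$. The substitution $u=\epsilon^{m+1}a$ takes distinct monomials in $\epsilon,u$ to distinct monomials in $\epsilon,a$. Hence $H(c+u)=0$. Putting $\epsilon=0$ gives $H=0$.
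\end{proof}

Fix a non-principal ultrafilter on the positive integers. The phrase ``almost all $i$'', limits in $i$, and ultraproducts all refer to it. The ultraproduct of rings $D_i$ is written $D^*$.

\begin{lemma}\label{lem:spread}
Let $T$ be affine of finite type over $\F_q$, and let $\tT$ be a pro-finite-\'etale torsor over its perfection, under a metrizable profinite group $G$. Let $Z\subset\tT$ be closed. Let $\xi_i\in\tT(D_i)$, with $D_i$ domains, and suppose that the resulting point of $\tT(D^*)$ lies in $Z$. Then there are $\kappa_i\in G$ with $\lim\kappa_i=1$ such that $\kappa_i\xi_i\in Z$ for almost all $i$.
\end{lemma}

\begin{proof}
Let $G=G_0\supset G_1\supset\cdots$ be a basis of open normal subgroups. The image of $Z$ in $\tT/G_m$ is a closed subset of a Noetherian space, so it is cut out by finitely many equations. It therefore contains the image of $\xi_i$ for almost all $i$. Since $G_m$ acts transitively on the fibers of $\tT\to\tT/G_m$, for these $i$ some element of $G_m$ moves $\xi_i$ into $Z$. For each $i$ choose such an element with $m\le i$ as large as possible.
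\end{proof}

\subsection{Scales}

We begin the proof of Theorem \ref{thm:zero}. Suppose that it fails. List the non-zero polynomials in $\F_q[a_{jl}]$, and choose a counterexample $(\Omega_i,x_i,y_i,P_i,b_i)$ for the product of the first $i$ of them. The coefficients of the $b_i$ define elements of $\Omega^*$ which are algebraically independent over $\F_q$.

Put $S_i=\pf{\Omega_i}{u}$ and $R_i=\pf{\Omega_i}{\epsilon}$. For $Q\in\cP$ put
\[
w_i(Q)=Q(\theta(x_i,u))\,y_i\in\Ig^\circ(S_i),\qquad \ol w_i(Q)=Q(\theta(x_i,b_i))\,y_i\in\Ig^\circ(R_i).
\]
A sequence $Q=(Q_i)$ in $\cP$ gives points $w(Q)\in\Ig^\circ(S^*)$ and $\ol w(Q)\in\Ig^\circ(R^*)$. The second is the image of the first under the substitutions $u\mapsto b_i$. For $P=(P_i)$ we have
\begin{equation}\label{eq:counter}
f(\ol w(P))=0,\qquad f(w(P))\neq0.
\end{equation}

A point of $\Ig^\circ$ with values in a domain containing $\Omega^*$ has a \emph{locus}, namely the closure of its image in $\Ig^\circ_{\Omega^*}$. For an irreducible closed $V\subset\Ig^\circ_{\Omega^*}$, let $V^\flat$ be its image in $\cC^\circ_{\Omega^*}$. As $\Ig^\circ\to\cC^\circ$ is integral, $V^\flat$ is closed and has the same finite dimension as $V$.

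A \emph{scale} is a sequence of integers $M=(M_i)$. It defines a map
\[
v_M\colon R^*\to[0,\infty],\qquad v_M(a)=\lim q^{-M_i}\operatorname{ord}_\epsilon(a_i),
\]
which is a valuation on the quotient of $R^*$ by the prime ideal $\{v_M=\infty\}$. Let $R_M$ be the valuation ring of the completed fraction field of this quotient. It is a test ring containing $\Omega^*$, and $\varpi=(\epsilon^{q^{M_i}})_i$ has valuation $1$ in it.

The sequences $x'=(\Fr^{M_i}x_i)_i$ and $b'=(b_i^{q^{M_i}})_i$ define a point of $\tX(\Omega^*)$ and an element of $R_M^n$. The latter is an arc over $\Omega^*$ in the variable $\varpi$. Its coefficients are algebraically independent over $\F_q$, since $(\Fr^{M_i})_i$ is an automorphism of $\Omega^*$.

\begin{lemma}\label{lem:limit}
Suppose that $P_i=(\Phi^{M_i}Q_i)P'_i$ with $Q_i\in\cP_0$, and let $Q_\infty=\lim Q_i\in\cP_0$. Then
\[
\ol w(P)=Q_\infty(\theta(x',b'))\,\ol w(P')\qquad\text{in }\Ig^\circ(R_M).
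\]
In particular, $\ol w(P)$ and $\ol w(P')$ agree over the residue field of $R_M$.
\end{lemma}

\begin{proof}
The product $R=\prod R_i$ is a test ring for the $\varpi$-adic topology. It maps continuously to each $R_i$ and to $R_M$. Consider $s=\theta(x',b')\in U(R)$. Choose an ideal of definition $I$, generated by a $p$-power root of $\varpi$, modulo which $s$ is an automorphism of $\pdiv$. Then $R/I$ is the product of the rings $R_i/IR_i$.

Write $Q_i=1+\sum_kc_{ik}W_k$, where $(W_k)$ is a basis of $\fP_0$ and $c_{ik}\in\Z_p$. Each sequence $c_k=(c_{ik})_i$ defines an endomorphism of $\pdiv_{R/I}$, because it takes finitely many values modulo each $p^m$. Put
\[
s'=1+\sum_kc_kW_k(s)\in1+\fn(R).
\]
By \eqref{eq:theta}, its $i$th component is $(\Phi^{M_i}Q_i)(\theta(x_i,b_i))$. Hence $s'\in U(R)$, and $s'$ carries $(\ol w_i(P'_i))_i$ to $(\ol w_i(P_i))_i$.

Now pass to $R_M$. For each $m$ we have $c_{ik}\equiv\lim_ic_{ik}$ modulo $p^m$ for almost all $i$. So $c_k$ becomes the scalar $\lim_ic_{ik}$, and $s'$ becomes $Q_\infty(\theta(x',b'))$.
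\end{proof}

Let $V_M$ be the locus of the image of $\ol w(P)$ over the residue field of $R_M$. If $M_i\le M'_i$ for almost all $i$, then $V_M\subset V_{M'}$. By \eqref{eq:counter}, $f$ vanishes on every $V_M$.

\begin{defn}
A scale $M$ is \emph{attained} by a sequence $P'$ in $\cP$ if $P_i\in\cP_{M_i}P'_i$ for all $i$, and $w(P')$ lies over $V_M^\flat$.
\end{defn}

If $M$ is attained by $P'$, then
\begin{equation}\label{eq:locus}
\text{$w(P')$ and the image of $\ol w(P')$ in $\Ig^\circ(R_M)$ both have locus $V_M$.}
\end{equation}
Indeed, the first locus contains the second, and the second contains $V_M$ by Lemma \ref{lem:limit}. The first has dimension at most $\dim V_M^\flat=\dim V_M$, so all three are equal.

\subsection{Proof of Theorem \ref{thm:zero}}

\emph{Step 1: a best approximation.}
Attained scales exist. If $P_i\in\cP_{M_i}$ for all $i$, then $V_M$ is the point $(y_i)_i$ by Lemma \ref{lem:limit}, and $M$ is attained by $P'=1$. Choose an attained scale $M$ for which $V=V_M$ has the largest possible dimension. Choose finitely many equations for $V^\flat$. Representing their coefficients by sequences, we obtain closed subsets $V_i^\flat\subset\cC^\circ_{\Omega_i}$.

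Since $f$ vanishes on $V^\flat$, \eqref{eq:counter} shows that $w_i(P_i)$ does not lie over $V^\flat_i$ for almost all $i$. Fix such an $i$, and an ideal of definition $I\subset S_i$ modulo which $\theta(x_i,u)$ is an automorphism of $\pdiv$. If $P_i\in\cP_NP'_i$, then by \eqref{eq:action} and \eqref{eq:Phi} the points $w_i(P_i)$ and $w_i(P'_i)$ have the same image in $\cC(S_i/\Fr^N(I))$. As $\bigcap_N\Fr^N(I)=0$, the integers $N$ for which
\begin{equation}\label{eq:best}
\text{there is $P'_i\in\cP$ with $P_i\in\cP_NP'_i$ and $w_i(P'_i)$ lying over $V_i^\flat$}
\end{equation}
are bounded above.

For almost all $i$, the integer $M_i$ satisfies \eqref{eq:best}. Replace it by the largest integer that does. This can only enlarge $V_M$, so the new scale is still attained. By the maximality of $\dim V$, we still have $V_M=V$.

Let $P'$ attain $M$. Write $P_i=(\Phi^{M_i}Q_i)P'_i$ with $Q_i\in\cP_0$, and put $Q_\infty=\lim Q_i$. We will contradict the maximality of the $M_i$.

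\smallskip
\emph{Step 2: from the arc to the formal neighborhood.}
Let $L$ be the function field of $V$, which is perfect, and let $\zeta\in\Ig^\circ(L)$ be the generic point of $V$. By \eqref{eq:locus}, the point $\ol w(P')$ embeds the coordinate ring of $V$ in $R_M$. Non-zero functions become units, because the reduction of this point also has locus $V$. We get an embedding $L\to R_M$, and hence an isometric embedding $\pf{L}{\varpi}\to R_M$. By Lemma \ref{lem:limit}, the image of $\ol w(P)$ in $\Ig^\circ(R_M)$ is the point
\[
Q_\infty(\theta(x',b'))\,\zeta\in\Ig^\circ(\pf{L}{\varpi}).
\]
Let $V'$ be its locus, and let $h_1,\dots,h_k$ be equations for $V'^\flat$. The series
\begin{equation}\label{eq:series}
h_j\big(Q_\infty(\theta(x',u))\,\zeta\big)\in\pf{L}{u}
\end{equation}
vanish at $u=b'$. Their coefficients lie in the perfect field generated by $x'$, $\zeta$ and the coefficients of the $h_j$. This field has finite transcendence degree over $\F_q$. By Lemma \ref{lem:generic}, the series \eqref{eq:series} are zero.

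\smallskip
\emph{Step 3: returning to the index $i$.}
Write the $h_j$ as linear combinations of finitely many functions on $\cC^\circ$ defined over $\F_q$. Let $\tau=(\tau_i)_i\in\A^d(\Omega^*)$ be the vector of all their coefficients, and let $h_{j,i}$ be the functions with coefficients $\tau_i$. Let $\tT$ be the product of $\tX$, $\Ig^\circ$ and the perfection of $\A^d$. It is a torsor as in Lemma \ref{lem:spread}, with group $\Gamma\times\Gamma$.

Form the series \eqref{eq:series} with the universal point of $\tT$ in place of $(x',\zeta,\tau)$. Their coefficients are functions on $\tT$. Let $Z$ be their common zero set. By Step 2, $(x',\zeta,\tau)$ lies in $Z$. The points $x'$ and $\tau$ are defined over $\Omega^*$, and $w(P')$ has the same locus as $\zeta$ by \eqref{eq:locus}. So $(x',w(P'),\tau)$ also lies in $Z$. Lemma \ref{lem:spread} gives $\kappa_i,\kappa'_i\in\Gamma$, tending to $1$, such that
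\[
\big(\kappa_i\Fr^{M_i}x_i,\ \kappa'_iw_i(P'_i),\ \tau_i\big)\in Z(S_i)\qquad\text{for almost all }i.
\]

Define $Q'_i\in\cP_0$ by $Q'_i(s)=\kappa_i'^{-1}Q_\infty(\kappa_is\kappa_i^{-1})\kappa'_i$. Then $\lim Q'_i=Q_\infty$. The functions $h_{j,i}$ are $\Gamma$-invariant. So, with a new set of variables $\tilde u$, membership in $Z$ says that
\[
h_{j,i}\big(Q'_i(\theta(\Fr^{M_i}x_i,\tilde u))\,w_i(P'_i)\big)=0\qquad\text{in }\pf{S_i}{\tilde u}.
\]
Substitute $\tilde u=u^{q^{M_i}}$, and put $P''_i=(\Phi^{M_i}Q'_i)P'_i$. By \eqref{eq:theta} we get $h_{j,i}(w_i(P''_i))=0$ for almost all $i$. Thus $w(P'')$ lies over $V'^\flat$.

\smallskip
\emph{Step 4: the contradiction.}
We have $P_iP_i''^{-1}=\Phi^{M_i}(Q_iQ_i'^{-1})$ and $\lim Q_iQ_i'^{-1}=1$. Hence there is a scale $M'$ with $\lim(M'_i-M_i)=\infty$ and $P_i\in\cP_{M'_i}P''_i$ for all $i$. An element of $R^*$ with $v_{M'}>0$ has $v_M=\infty$, so
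\[
V\subset V'\subset V_{M'}.
\]
By Step 3, $M'$ is attained by $P''$. The maximality of $\dim V$ forces $V=V'=V_{M'}$. But then $M'_i$ satisfies \eqref{eq:best} for almost all $i$, contrary to the choice of $M_i$. \qed

\section{Proofs of the main theorems}

Let $K$ be a finite separable extension of $\F_p(t_1,\dots,t_e)$, with $e\geq1$. The Hasse derivatives $\partial^{(\beta)}$, for $\beta\in\Z^e_{\geq0}$, are the coefficients of the unique homomorphism
\[
\Ks\to\Ks[[T_1,\dots,T_e]],\qquad a\mapsto\sum_\beta\partial^{(\beta)}(a)T^\beta,
\]
which sends $t_k$ to $t_k+T_k$ and has $\partial^{(0)}=\mathrm{id}$. A \emph{differential polynomial} is a polynomial over $\ol K$ in finitely many of the symbols $\partial^{(\beta)}z_j$.

\subsection{The differential equation}

\begin{theorem}\label{thm:diff}
Let $A\to X$ and $B\to Y$ be as in the introduction, over this field $K$, and let $z\colon X\to\A^n_K$ be \'etale. Suppose that the generic point of $X$ is not isogenous to a point of $Y$. Then there is a non-zero differential polynomial which vanishes at $z(x)$ for every $x\in X(\Ks)$ isogenous to a point of $Y$.
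\end{theorem}

\begin{proof}
\emph{Step 1: reduction to one leaf.}
Differential polynomials can be multiplied, so we may split the problem into finitely many cases. We may thus replace $K$ by a finite separable extension, treating the components of $X$ separately. We may also replace $X$ by an integral \'etale $X$-scheme $X'$. Indeed, the $\Ks$-points in the image of $X'$ lift to $X'(\Ks)$, and $z$ maps the others into a hypersurface. Finally, we may replace $Y$ by a scheme of finite type surjecting onto it, and $A$ and $B$ by isogenous abelian schemes.

Let $\pdiv_0/\F_q$ be a standard group whose Newton polygon is the generic one of $A$. By Lemma \ref{lem:toleaf} we may assume that $K\supset\F_q$ and that $A$ comes from a map $X\to\cC(\pdiv_0)$. Discard the points of $Y$ with a different Newton polygon. By the same lemma and Noetherian induction, we may assume that $B$ comes from a map $Y\to\cC(\pdiv_0)$.

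To keep track of the base field, let $\cE_k/K$ be an elliptic curve with $j$-invariant $t_k$, and put $\cE=\prod_k\cE_k$. It is ordinary, and we may assume that it has a level $r$ structure. Put
\[
\pdiv=\pdiv_0^4\times(\mu_{p^\infty}\times\Q_p/\Z_p)^e,\qquad\cC=\cC(\pdiv).
\]
Spread out $K$ to an integral affine scheme $\cB$, \'etale over $\A^e_{\F_q}$. Spread out $X$ and $Y$ to $\cB$-schemes $\cX$ and $\cY$ of finite type. After shrinking, $\cX$ is integral and affine, the map $(t,z)\colon\cX\to\A^{e+n}$ is \'etale, and $A^4\times\cE$ and $B^4\times\cE$ define morphisms $\cX\to\cC$ and $\cY\to\cC$.

By generic flatness we can partition $\cY$ into finitely many locally closed pieces, each flat over a closed subvariety of an affine open subset of $\cC$. We treat each piece separately. So we assume that $\cY$ is flat over a closed subvariety $W\subset\cC^\circ$. Apply Theorem \ref{thm:zero} to a finite set of generators of the ideal of $W$, and let $\Delta$ be the product of the resulting polynomials.

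\smallskip
\emph{Step 2: the differential polynomial.}
Choose $c=(c_1,\dots,c_e)$ in $(\epsilon\Fpbar[\epsilon])^e$ such that $c_1$ has non-zero linear term and $\Delta(c,\cdot)$ is a non-zero polynomial in the coefficients of the remaining $n$ series. Define
\[
\sigma\colon\Ks\to\Ks[[\epsilon]],\qquad\sigma(a)=\sum_\beta\partial^{(\beta)}(a)\,c^\beta.
\]
The coefficient of $\epsilon^l$ in $\sigma(a)$ is a linear form in the $\partial^{(\beta)}a$ with $|\beta|\le l$, in which $\partial^{(l,0,\dots,0)}a$ occurs. These linear forms are therefore independent, and
\[
G(z)=\Delta(c,\sigma(z)-z)
\]
is a non-zero differential polynomial.

Suppose that $x\in X(\Ks)$ is isogenous to $y\in Y(\ol K)$ and that $G(z(x))\neq0$. We will show that the generic point of $X$ is isogenous to a point of $Y$, which proves the theorem.

\smallskip
\emph{Step 3: applying the zero estimate.}
Put $\Omega=\ol K$. Extend $\sigma$ uniquely to a map $\Omega\to\pf{\Omega}{\epsilon}$. Choose $\tilde x\in\tX(\Omega)$ above $x$, and $\tilde y\in\Ig^\circ(\Omega)$ above the image of $y$. Lemma \ref{lem:orr} gives a polarization-preserving quasi-isogeny
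\[
\psi\times\mathrm{id}\colon A_x^4\times\cE\to B_y^4\times\cE,
\]
and hence an element $\gamma\in J$. Let $b$ be the arc $(c,\sigma(z(x))-z(x))$. Then $\Delta(b)\neq0$ and $\sigma(\tilde x)=\tilde x+b$. By Proposition \ref{prop:isogeny}(2),
\[
\big(\gamma\,\theta(\tilde x,b)\,\gamma^{-1}\big)\tilde y=\sigma(\tilde y).
\]
This point lies over $W$, since $W$ is defined over $\F_q$. Put $S=\pf{\Omega}{u}$, with $e+n$ variables. By Theorem \ref{thm:zero}, the point
\[
w=\big(\gamma\,\theta(\tilde x,u)\,\gamma^{-1}\big)\tilde y\in\Ig^\circ(S)
\]
also lies over $W$. Let $\xi\in\cX(S)$ be the image of $\tilde x+u$. By Proposition \ref{prop:isogeny}(1), $\psi\times\mathrm{id}$ lifts to a quasi-isogeny $A^4_\xi\times\cE_\xi\to A_w$ over $S$.

\smallskip
\emph{Step 4: returning to $Y$.}
The ring $S$ is a local domain. The scheme $\cY\times_W\Spec S$ is flat over it, and $y$ is a point of the closed fiber. By going-down there are a local domain $S'\supset S$, with residue field $\Omega$, and a point $\eta\in\cY(S')$ which reduces to $y$ and has the same image in $W$ as $w$. We obtain a quasi-isogeny
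\[
A_\xi^4\times\prod_k\cE_{k,\xi}\longrightarrow B^4_\eta\times\prod_k\cE_{k,\eta}
\]
over $S'$ lifting $\psi\times\mathrm{id}$. It respects the displayed factors, since a homomorphism of abelian schemes over $S'$ which vanishes on the closed fiber is zero. Let $\Omega'$ be an algebraic closure of the fraction field of $S'$. By Poincar\'e reducibility, $A_\xi$ and $B_\eta$ are isogenous over $\Omega'$.

It remains to check that $\xi$ and $\eta$ lie over the same point of $\cB$. For some $N$ we have an isogeny $\cE_{k,\xi}\to\cE_{k,\eta}$ over $S'$ which lifts multiplication by $N$. It is zero on the prime-to-$p$ part of $\cE_{k,\xi}[N]$, and it induces zero on the multiplicative subgroups and on the \'etale quotients of the $p$-parts, because it does so on the closed fiber. Over $\Omega'$ the connected--\'etale sequence splits canonically, so the isogeny kills $\cE_{k,\xi}[N]$. Its degree is $N^2$, so the two curves are isomorphic over $\Omega'$. Thus $t_k(\xi)=t_k(\eta)$ for all $k$. As $\cB$ is \'etale and separated over $\A^e$, and the two maps $\Spec S'\to\cB$ agree at the closed point, they are equal.

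Finally, the coordinates of $\xi$ are algebraically independent, so $\xi$ lies over the generic point of $\cX$. It makes $\Omega'$ an extension of $K(X)$, and $\eta$ is a point of the $K$-scheme $Y$ with values in $\Omega'$. Hence the generic point of $X$ is isogenous to a point of $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

We first rewrite a non-zero differential polynomial $G$. Let $Q$ be a power of $p$ exceeding all entries of the multi-indices occurring in $G$. Each $z\in K^n$ can be written uniquely as
\[
z_j=\sum_{\beta\in\{0,\dots,Q-1\}^e}t^\beta y_{j\beta}^{Q},\qquad y_{j\beta}\in K.
\]
For $\beta'$ in the same range we have $\partial^{(\beta')}z_j=\sum_\beta\binom{\beta}{\beta'}t^{\beta-\beta'}y_{j\beta}^Q$. This substitution is unitriangular. Therefore
\begin{equation}\label{eq:weil}
G(z)=G'\big((y_{j\beta}^Q)_{j,\beta}\big)
\end{equation}
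for a non-zero ordinary polynomial $G'$. As $K$ is infinite, $G$ does not vanish on all of $K^n$.

Now let $X$ and $Y$ be as in Theorem \ref{thm:main}. The hypothesis passes to dense open subsets of $X$, so it is enough to find one point, and we may assume that there is an \'etale map $z\colon X\to\A^n$. All the data descend to a finitely generated field $K\subset F$. Since $F\neq\Fpbar$, we may take $K$ infinite, and we choose a separating transcendence basis of $K$.

Let $G$ be given by Theorem \ref{thm:diff}, and multiply it by a non-zero polynomial in $z$ vanishing on the complement of $z(X)$. Choose a point of $K^n$ where the product is non-zero. It lifts to a point of $X(\Ks)\subset X(F)$, and this point is not isogenous to a point of $Y$. \qed

\subsection{Proof of Theorem \ref{thm:density}}

Part (1) is Theorem \ref{thm:diff} with $e=1$.

For (2), let $z$ range over the tuples in $\F_p[t]^n$ with entries of degree less than $h$. The $y^Q_{j\beta}$ then range independently over sets with at least $p^{\lfloor h/Q\rfloor}$ elements. By \eqref{eq:weil} and the Schwartz--Zippel lemma, $G$ vanishes on a proportion at most $\deg(G')\,p^{-\lfloor h/Q\rfloor}$ of these tuples. So we may take $\delta=1/Q$.

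For (3), note that $1,t,\dots,t^{Q-1}$ is also a basis of $K_v$ over its subfield of $Q$th powers. So $z\mapsto(y_{j\beta})$ extends to a homeomorphism $K_v^n\to K_v^{nQ}$. The zero set of a non-zero polynomial is closed in $K_v^{nQ}$ and has empty interior. \qed

\section{Additional results}

\subsection{Newton strata}

\begin{proof}[Proof of Theorem \ref{thm:newton}]
Let $\pdiv/\F_q$ be standard with polygon $\nu$, and put $K=\F_q(t)$. Fix, independently of $D$, an irreducible open $X\subset\cC(\pdiv)_K$ with an \'etale map to $\A^{c(\nu)}_K$. Lift $D\cap N_\nu$ to level $r$, and let $Y$ be the closure of its image in $\Agr_K$. Then $\dim Y<c(\nu)$.

Suppose that the generic point $\xi$ of $X$ is isogenous to $y\in Y(\Omega)$, where $\Omega=\ol{K(X)}$. Let $L\subset\Omega$ be the algebraic closure of $K(y)$. By \S\ref{sec:leaves}(b), there are an abelian variety $B'/L$ with $B'[p^\infty]\simeq\pdiv_L$ and an isogeny $B'_\Omega\to A_{\xi,\Omega}$. The prime-to-$p$ part of its kernel is defined over $L$. So is the $p$-part, since it is the kernel of an element of $\End(\pdiv_\Omega)=E$. Hence $A_{\xi,\Omega}$ descends to $L$. As $L$ is algebraically closed, its polarization and level structure descend too. So $\xi\in X(L)$. This is impossible, since $L$ has transcendence degree less than $\dim X$ over $K$.

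Theorem \ref{thm:density} now gives a point of $X$, lying over a $K$-point of $\A^{c(\nu)}$, which is not isogenous to a point of $Y$. Its degree over $K$ is at most the degree of $X\to\A^{c(\nu)}$, which does not depend on $D$.

In the ordinary case, take $r\in\{3,5\}$ and $\F_q=\F_p(\zeta_r)$. The leaf is open in $\Agr$. The moduli scheme over $\Z[\zeta_r,1/r]$ is smooth of finite type, so it is covered by finitely many open sets which are \'etale over affine space. Using these charts, we get a bound independent of $p$.
\end{proof}

\subsection{Examples over $\F_p(t)$}

Put $k=g-2\geq2$. A \emph{cover of type $k$} is a separable double cover $C'\to C$ of smooth projective curves, with $C$ of genus $3$, ramified as follows. If $p$ is odd, it has $2k$ branch points. If $p=2$, it has $k$ branch points, and near each it is given by $w^2+w=1/x$ for a local parameter $x$.

In both cases $C'$ has genus $k+5$. If $\iota$ is the involution, the Prym variety $(1-\iota)\operatorname{Jac}(C')$ has dimension $g$. Over $\mathbb{C}$, the Prym varieties of type $2$ are known to depend on ten moduli \cite{BCV}. We will see this in every characteristic by degeneration.

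\begin{lemma}\label{lem:unirational}
There is a cover of type $k$ over a finitely generated purely transcendental extension of $\F_p$, of which every cover of type $k$ in characteristic $p$ is geometrically a specialization.
\end{lemma}

\begin{proof}
A deformation of $C$ and its branch points lifts to a deformation of the cover: the \'etale part lifts uniquely, and one patches it with the local equations $w^2=x$ or $w^2+w=1/x$ (see \cite{HS} for formal patching). So it suffices to account for those covers in which $C$, with its branch points, is generic.

Let $C$ be the generic plane quartic through four fixed points $x_0,\dots,x_3\in\mathbb{P}^2(\F_p)$, no three collinear. It is the generic $4$-pointed curve of genus $3$, and it is defined over a purely transcendental field $k_0$. Put $\mathscr L=\cO(x_1+x_2+x_3+(k-3)x_0)$. Then $(C,\mathscr L)$ is the generic curve of genus $3$ with a line bundle of degree $k$. We show that all the covers in question occur in a family over an open subset of an affine space over $k_0$. The generic member of that family proves the lemma.

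If $p$ is odd, use the family $w^2=s$, with $s\in H^0(\mathscr L^2)$.

Let $p=2$, and write a cover as $w^2+w=f$. Let $\mathfrak b$ be a reduced effective divisor containing the branch points, with $H^1(\cO(\mathfrak b))=0$. At each point $x$ there is a Laurent series $h_x$, zero for all but finitely many $x$, such that $f+h_x^2+h_x$ has poles bounded by $\mathfrak b$. The vanishing of $H^1$ gives a rational function $h$ such that each $h-h_x$ has poles bounded by $\mathfrak b$. Replacing $f$ by $f+h^2+h$, we may assume that $f\in H^0(\cO(2\mathfrak b))$.

For $k\geq3$, take $\mathfrak b$ to be the branch divisor. We get the family $w^2+aw=s$, with $a\in H^0(\mathscr L)$ and $s\in H^0(\mathscr L^2)$.

For $k=2$, let the branch points be $x_1,x_2$, and take $\mathfrak b=x_1+x_2+x_3$. Write the polar part of $f\in H^0(\cO(2\mathfrak b))$ at $x_3$ as $\alpha x^{-2}+\beta x^{-1}$. The cover is unramified at $x_3$ exactly when $\alpha=\beta^2$. The linear forms $\alpha$ and $\beta$ are independent, since $H^1(\cO(2x_1+2x_2))=0$. So this equation defines an affine space.
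\end{proof}

\begin{proposition}\label{prop:prym}
The Prym variety of the cover in Lemma \ref{lem:unirational} is ordinary and geometrically simple, and it is not geometrically isogenous to a product of Jacobians.
\end{proposition}

\begin{proof}
The failure of any one of these properties passes to specializations. For the third this follows from stable reduction. So it suffices to find, for each property, one cover of type $k$ which has it.

We use the following construction. Let $Z$ be a nodal curve over an algebraically closed field $\Omega$, with an involution $\iota$ which exchanges the branches at every node it fixes. Choose parameters on the branches of the nodes, permuted by $\iota$. Replace the equation $xx'=0$ at each node $e$ by $xx'=q_e$, with one variable $q_e=q_{\iota e}$ for each orbit of nodes. By formal patching this deforms $(Z,\iota)$ over $\Omega[[q_e]]$, with smooth generic fiber. A fixed node contributes the fixed scheme $x^2=q_e$. This gives two branch points if $p$ is odd, and one branch point of the required kind if $p=2$.

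\smallskip
\emph{The graphs.}
Let $\mathsf G_2$ be the following trivalent graph. It contains a cycle with vertices $v_j$, for $j\in\Z/8\Z$, and four more vertices $a,a',b,b'$. These are joined to $\{v_1,v_3\}$, $\{v_5,v_7\}$, $\{v_2,v_4\}$ and $\{v_6,v_8\}$ respectively. There are also edges $aa'$ and $bb'$. Let $\iota$ be the involution with $\iota v_j=v_{j+4}$, $\iota a=a'$ and $\iota b=b'$. Obtain $\mathsf G_{k+1}$ from $\mathsf G_k$ by subdividing two edges exchanged by $\iota$ and joining the two new vertices.

The graph $\mathsf G_k$ has genus $k+5$. The involution fixes no vertex and reverses $k$ edges. Apply the construction to the union of projective lines with dual graph $\mathsf G_k$. By Riemann--Hurwitz, the result is a cover of type $k$. Regard it over a complete algebraically closed field, with a real valuation $v$ such that the numbers $v(q_e)$, one for each orbit, are positive and linearly independent over $\Q$.

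Over such a field, an abelian variety with totally degenerate reduction is a quotient $T/\Lambda$ of a torus by a lattice. In particular it is ordinary. The valuation gives a pairing $\Lambda\times X^*(T)\to\mathbb{R}$, functorial in the abelian variety \cite{BL}. For a totally degenerate Jacobian, both lattices are the first homology of the dual graph. The pairing is $\sum_e\mathrm{length}(e)\,\ell_e\otimes\ell_e$, where $\ell_e$ is the coefficient of the edge $e$ in a cycle \cite{BR}. So our Prym variety is ordinary, and up to isogeny its pairing is
\[
\sum_ev(q_e)\,\ell_e\otimes\ell_e\qquad\text{on }H^-=H_1(\mathsf G_k,\Q)^{\iota=-1}.
\]

For $k=2$, the coefficients $\xi_1,\dots,\xi_4$ of the edges $v_jv_{j+1}$, $1\le j\le4$, are coordinates on $H^-$. Up to sign the forms $\ell_e$ are
\begin{gather*}
\xi_1,\ \xi_2,\ \xi_3,\ \xi_4,\qquad\xi_1-\xi_2,\ \xi_2-\xi_3,\ \xi_3-\xi_4,\ \xi_1+\xi_4,\\
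\xi_1-\xi_2+\xi_3+\xi_4,\qquad\xi_1-\xi_2+\xi_3-\xi_4.
\end{gather*}
When $k$ increases by one, so does $\dim H^-$, and the old space is the kernel of the form of the joining edge. So for every $k$, all the $\ell_e$ are non-zero on $H^-$.

\smallskip
\emph{Simplicity.}
Complementary abelian subvarieties of the Prym variety give an orthogonal decomposition $H^-=H'\oplus H''$. Since the $v(q_e)$ are independent, each $\ell_e$ vanishes on exactly one of $H'$ and $H''$. The three forms at a vertex have a signed sum equal to zero, so they vanish on the same summand. As $\mathsf G_k$ is connected, all the $\ell_e$ vanish on the same summand, which must be zero.

\smallskip
\emph{Jacobians, for $k=2$.}
The squares of the first eight forms span the monomials $\xi_j^2$, $\xi_1\xi_2$, $\xi_2\xi_3$, $\xi_3\xi_4$ and $\xi_1\xi_4$. Modulo these, the squares of the last two are $2\xi_1\xi_3\mp2\xi_2\xi_4$. So the ten squares are independent, and the values of the pairing span a $\Q$-vector space of dimension $10$. This dimension is an isogeny invariant. For a totally degenerate Jacobian of genus $m\geq2$ it is at most $3m-3$, the largest number of edges of a stable graph, and for $m=1$ it is $1$. So it is at most $9$ for a product of Jacobians of total dimension $4$. Hence our Prym variety of type $2$, which we call $\Pi$, is not isogenous to such a product.

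\smallskip
\emph{Jacobians, for $k>2$.}
On the curve $C'$ defining $\Pi$, glue $k-2$ pairs of points exchanged by $\iota$. Apply the construction with all the $q_e$ equal to one variable. We get a cover of type $k$ over a discretely valued field. Its Prym variety has semistable reduction, with abelian part isogenous to $\Pi$. The abelian part of the semistable reduction of a Jacobian is a product of Jacobians. So this Prym variety is not isogenous to a product of Jacobians.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Spread out the Prym variety of Proposition \ref{prop:prym} to an abelian scheme $A$ over a dense open $X\subset\A^n_{\F_p}$. Put $K=\F_p(t)$. Let $Y/K$ be the disjoint union of the following: the Torelli locus of stable curves of compact type in $\Agr$, the non-ordinary locus in $\Agr$, and the products $\mathcal A_m[r]\times\mathcal A_{g-m}[r]$ for $0<m<g$. By Proposition \ref{prop:prym}, the generic point of $X_K$ is not isogenous to a point of $Y$.

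Over an algebraically closed field, every abelian variety is isogenous to a principally polarized one. So a point which is not isogenous to a point of $Y$ has the three required properties. Only $O(p^{(n-1)h})$ of the tuples lie outside $X(K)$, and Theorem \ref{thm:density}(2) completes the proof.
\end{proof}

\begin{thebibliography}{dGFS25}

\bibitem[Amb18]{Amb} E.~Ambrosi, \emph{Specialization of N\'eron--Severi groups in positive characteristic}, arXiv:1810.06481.

\bibitem[BR15]{BR} M.~Baker and J.~Rabinoff, \emph{The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves}, Int. Math. Res. Not. (2015), 7436--7472.

\bibitem[BCV95]{BCV} F.~Bardelli, C.~Ciliberto and A.~Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. \textbf{96} (1995), 115--147.

\bibitem[BL91]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

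\bibitem[Bui95]{Bui} A.~Buium, \emph{Geometry of differential polynomial functions, III: moduli spaces}, Amer. J. Math. \textbf{117} (1995), 1--73.

\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017), 649--766.

\bibitem[Cha08]{Cha} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. \textbf{12} (2008), 193--202.

\bibitem[CO12]{CO} C.-L.~Chai and F.~Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. \textbf{176} (2012), 589--635.

\bibitem[Chr18]{Chr} A.~Christensen, \emph{Specialization of N\'eron--Severi groups in characteristic $p$}, arXiv:1810.06550.

\bibitem[DvH22]{DvH} M.~D'Addezio and P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[dGFS25]{dGFS} O.~de Gaay Fortman and A.~N.~Shankar, \emph{Powers of abelian varieties over $\overline{\mathbb Q(t)}$ not isogenous to a Jacobian}, arXiv:2511.19410.

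\bibitem[HS99]{HS} D.~Harbater and K.~Stevenson, \emph{Patching and thickening problems}, J. Algebra \textbf{212} (1999), 272--304.

\bibitem[Hru96]{Hru} E.~Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

\bibitem[Kat81]{Kat} N.~Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981, 138--202.

\bibitem[LS25]{LS} Y.~H.~J.~Lam and A.~N.~Shankar, \emph{A characteristic $p$ analogue of the Andr\'e--Pink--Zannier conjecture}, arXiv:2505.12521.

\bibitem[MZ20]{MZ} D.~Masser and U.~Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. \textbf{191} (2020), 635--674.

\bibitem[MP12]{MP} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206.

\bibitem[Oor04]{Oor} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004), 267--296.

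\bibitem[Orr15]{Orr} M.~Orr, \emph{On compatibility between isogenies and polarisations of abelian varieties}, arXiv:1506.04011.

\bibitem[ST18]{ST18} A.~N.~Shankar and J.~Tsimerman, \emph{Unlikely intersections in finite characteristic}, Forum Math. Sigma \textbf{6} (2018); arXiv:1610.03552.

\bibitem[ST21]{ST21} A.~N.~Shankar and J.~Tsimerman, \emph{Abelian varieties not isogenous to Jacobians over global fields}, arXiv:2105.02998.

\bibitem[Tsi12]{Tsi} J.~Tsimerman, \emph{The existence of an abelian variety over $\overline{\mathbb Q}$ isogenous to no Jacobian}, Ann. of Math. \textbf{176} (2012), 637--650.

\end{thebibliography}

\end{document}
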